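\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\arXiv}[1]{\href{https://arxiv.org/abs/#1}{arXiv:#1}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\ZZ}{\mathcal{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{The optimal success probability of local algorithms\\ for random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that on a random $k$-SAT formula with $n$ variables at the satisfiability threshold, the best local algorithm finds a solution with probability $2^{-n}\exp\{(\frac12+o_k(1))\,n\ln^2k/k\}$. The upper bound is uniform in the radius. It holds for factors of i.i.d., for sequential local algorithms such as PPZ, and for $o(\ln n)$ rounds of message passing over a finite alphabet. All of these therefore need $2^{(1-o_k(1))n}$ restarts, and none can improve the order $\ln^2k/k$ of the savings obtained by Lincoln and Yedidia. The previous bound for local algorithms, due to Bresler and Huang, was $\exp(-\widetilde\Omega(n^{1/3}))$. One round of bit flipping from a random start attains our bound, including the constant $\frac12$. We also prove matching bounds at lower clause densities.
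\end{abstract}

\section{Introduction}\label{sec:intro}

This paper determines how many times a local algorithm must be restarted before it solves a random $k$-SAT formula. Near the satisfiability threshold, a uniformly random assignment is a solution with probability about $2^{-n}$. We prove that no local algorithm, whatever its radius, improves on this by more than a factor $\exp\{(\frac12+o_k(1))\,n\ln^2k/k\}$, and that an algorithm of radius one gains this factor.

The upper bound is proved by following what the variables know about the final output as messages reach them. At some moment this knowledge is nearly, but not quite, complete. We show that the output is then confined to a small set, while the formula is still random enough to make every member of that set an unlikely solution. We first describe the model and the earlier work.

\paragraph{The random $k$-SAT model}
The formula $\Phi$ has $n$ Boolean variables and $M=\lfloor\alpha n\rfloor$ clauses. Each clause is a disjunction of $k$ literals, and the $kM$ literals are independent and uniform. We let $n\to\infty$ with $k$ large and fixed, and we measure the density by
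\[
y=k\alpha2^{-k},\qquad 1\le y\le k .
\]
A fixed assignment satisfies $\Phi$ with probability $(1-2^{-k})^M\approx e^{-ny/k}$. Solutions exist with high probability (w.h.p.) up to a threshold $\alpha=2^k\ln2-O(1)$, which corresponds to $y\approx k\ln2$ \cite{AP,DSS}. Coja-Oghlan's algorithm \cite{CO} finds one in polynomial time for $y\le(1-o_k(1))\ln k$. Our concern is the range between these two densities.

\paragraph{Local algorithms and restarts}
A local algorithm sets each variable after inspecting a neighbourhood of bounded radius, equipped with random labels. A sequential local algorithm visits the variables in random order, and may also inspect the nearby values already chosen. Examples are the PPZ algorithm \cite{PPZ}, and Belief or Survey Propagation guided decimation in random order with a bounded number of iterations \cite{GS2}.

Such an algorithm can be restarted until it succeeds, so its success probability matters even when it is exponentially small. Vyas and Williams \cite{VW} showed that PPZ solves random $k$-SAT at the threshold in time $2^{n(1-\Omega(\ln k/k))}$. Lincoln and Yedidia \cite{LY} improved this to $2^{n(1-\Omega(\ln^2k/k))}$ by sampling random assignments and searching around those that satisfy unusually many clauses. This leaves the question of whether a cleverer local rule could save more, perhaps even a constant fraction of the exponent.

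The known negative results are far from answering it. Gamarnik and Sudan \cite{GS2} ruled out a class of sequential local algorithms for the related NAE-$k$-SAT problem. Bresler and Huang \cite{BH} proved that for $y=\kappa\ln k$, with $\kappa$ a constant larger than $\kappa^*\approx4.911$, a local algorithm succeeds with probability at most $\exp(-\widetilde\Omega(n^{1/3}))$. Huang and Sellke \cite{HS} showed that polynomials of degree $o(n)$ succeed with probability $o(1)$, and took this as evidence that exponential time is needed. For Lipschitz algorithms in spin glasses they obtain bounds $e^{-cn}$, but $c$ depends on the Lipschitz constant. Exponential lower bounds for random $k$-SAT are known for particular algorithms, such as DPLL \cite{ABM} and Walksat \cite{CHH}. Bounds of the form $2^{(1-o_k(1))n}$ are known for PPSZ on specially constructed formulas \cite{CSTT}. To our knowledge, no bound $e^{-cn}$ with $c$ independent of the radius was known for local algorithms on random $k$-SAT.

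Some restriction on the algorithm appears to be necessary, since algorithms for $k$-SAT with running time $2^{o(n)}$ have recently been announced \cite{Cl,OAI}. Our result shows that restarting a message passing heuristic cannot approach this performance, even on random inputs.

\paragraph{Main result}
Put
\begin{equation}\label{eq:I}
I=\frac yk-\frac{\ln k\,\ln y}{2k},\qquad \eps_k=\frac{\ln k\,\ln\ln k}{k}.
\end{equation}
The following statement summarizes Theorems \ref{thm:mp}--\ref{thm:alg} of Section \ref{sec:def}.

\begin{theorem}[Informal]\label{thm:informal}
For large $k$ and $1\le y\le k$, the largest probability with which a local or sequential local algorithm solves $\Phi$ is $\exp\{-n(I+O(\eps_k))\}$. At the satisfiability threshold this is
\[
2^{-n}\exp\Bigl\{\Bigl(\frac12+o_k(1)\Bigr)\frac{\ln^2k}{k}\,n\Bigr\}.
\]
The upper bound also holds for message passing with $o(\ln n)$ bits per edge.
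\end{theorem}

The first term of $I$ is the cost of guessing, and the second is all that local computation can save. The theorem determines the exponent to leading order when $y\gg\ln k\ln\ln k$, and the savings to leading order when $\ln y\gg\ln\ln k$. It does not locate the polynomial time threshold, and we make no claim about low degree polynomials.

\paragraph{A summary of the proof}
Group the variables according to the messages they have received, and deliver the messages of each round to one variable at a time. This gives a slowly changing sequence of partitions. For an assignment $\sigma\in\{0,1\}^n$, let $\sigma^t\in[0,1]^n$ be its average over the classes of the $t$-th partition. If $\sigma$ is the output, then $\sigma^t=\sigma$ at the end.

We stop when two independent samples from the product measure with mean $\sigma^t$ first come within expected distance about $n\ln y/k$ of each other. There are then at most about $\exp\{n\ln k\ln y/(2k)\}$ candidates for $\sigma$. Moreover, edges that have carried the same information can be exchanged without affecting the run so far. Using this remaining randomness, we show that each candidate is a solution with conditional probability at most about $e^{-H(\sigma^t)}$. Here $H$ is the extension to $[0,1]^n$ of the number of violated clauses. It remains to prove that $H(\sigma^t)$ is nearly $ny/k$, in the sense of exponential moments.

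\subsection{A gap at intermediate overlap}

For $p\in[0,1]^n$ define the \emph{spread}
\begin{equation}\label{eq:D}
D(p)=\frac1n\sum_{v=1}^n2p_v(1-p_v).
\end{equation}
Two independent samples with mean $p$ have expected overlap $1-2D(p)$. The key estimate, Theorem \ref{thm:gap}, says that message passing cannot find a vector of spread about $\ln y/k$ whose energy $H$ is much below the average value $ny/k$. A union bound over all vectors is too weak at this spread. We therefore stop the algorithm a second time, at the larger spread $6\ln k/k$, where a union bound does work. This second step produces the sharp constant $\frac12$.

Moving an overlap continuously until it reaches a forbidden value is the overlap gap method of Gamarnik and Sudan \cite{GS}, developed further in \cite{RV,CGPR} and, for $k$-SAT, in \cite{BH}. Those proofs run the algorithm on several correlated inputs. Here the interpolation takes place inside a single run, so the rare event of success is needed only once. Conditioning on local types and rewiring the edges is the idea behind the coloured configuration model of Bordenave and Caputo \cite{BC} and Bowen's formula for the $f$-invariant \cite{Bow}.

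\paragraph{Outline of the paper}
Section \ref{sec:def} gives the definitions and the precise statements. Section \ref{sec:main} proves the upper bounds from Theorem \ref{thm:gap}, which is established in Section \ref{sec:gap}. Section \ref{sec:alg} analyses the matching algorithm.

\section{Definitions and main result}\label{sec:def}

\paragraph{Formulas}
A \emph{slot} is a pair $u=(a,i)\in[M]\times[k]$, the $i$-th position of clause $a$. The formula $\Phi$ gives each slot a variable $\nu(u)\in[n]$ and a sign $s(u)\in\{0,1\}$, all independent and uniform. The literal in slot $u$ is false under $\sigma$ if $\sigma_{\nu(u)}=s(u)$. The degree of a variable is the number of slots it occupies. Writing $x^{[1]}=x$ and $x^{[0]}=1-x$, set
\begin{equation}\label{eq:H}
H(p)=\sum_{a=1}^M\prod_{i=1}^k p_{\nu(a,i)}^{[s(a,i)]},\qquad p\in[0,1]^n.
\end{equation}
On $\{0,1\}^n$ this counts violated clauses. We call $x\in\{0,1\}^n$ a \emph{near-solution} if it is within Hamming distance $n\ln y/(2k)$ of some $\sigma\in\{0,1\}^n$ with $H(\sigma)\le n/k$.

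\paragraph{Message passing algorithms}
Let $R\ge1$ and $Q\ge2$. An \emph{$(R,Q)$-algorithm} consists of fixed seeds $\omega_v,\omega_a\in[Q]$ for the variables and clauses, and arbitrary rules $\varphi_1,\dots,\varphi_R$ with values in $[Q]$. It defines \emph{views} $c_0(v),\dots,c_{R+1}(v)$ of the variables and \emph{histories} $e_0(u),\dots,e_R(u)$ of the slots $u=(a,i)$. Initially
\[
c_0(v)=(0,\omega_v),\qquad e_0(u)=\bigl(i,\omega_a,s(a,1),\dots,s(a,k)\bigr).
\]
For $r\ge1$,
\begin{align*}
c_r(v)&=\bigl(r,\ \omega_v,\ \text{the multiset of }e_{r-1}(u)\text{ over all }u\text{ with }\nu(u)=v\bigr),\\
\mu_r(u)&=\varphi_r\bigl(c_r(\nu(u)),\ e_{r-1}(u),\ (c_r(w))_{w\in[n]}\bigr),\\
e_r(u)&=\bigl(e_{r-1}(u),\ \mu_r(a,1),\dots,\mu_r(a,k)\bigr).
\end{align*}
In words, each variable sends a symbol $\mu_r(u)$ through each of its slots, and each clause forwards everything it receives. Nothing is forgotten, since $c_r(v)$ determines $c_{r-1}(v)$. The last argument of $\varphi_r$ allows global decisions, such as fixing the most biased variables.

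A \emph{possible output} is any $x\in\{0,1\}^n$ such that $x_v=x_w$ whenever $c_{R+1}(v)=c_{R+1}(w)$. Thus the final decision rule may be chosen with full knowledge of $\Phi$.

\paragraph{Local and sequential local algorithms}
Two variables are adjacent if they share a clause. The ball $B_\ell(v)$ consists of the root $v$, the clauses containing a variable at distance less than $\ell$ from $v$, and the variables of these clauses. Give every variable and clause an independent uniform label in $[0,1]^2$, whose first coordinate we call its priority.

A \emph{sequential local algorithm} of radius $\ell$ visits the variables in order of increasing priority. It sets $v$ by applying a rule $f$ to the ball $B_\ell(v)$, together with its signs, its labels and the values already set in it. The rule is measurable, does not depend on $n$, and is invariant under renaming variables and clauses. If $f$ ignores the values already set, we obtain a \emph{local algorithm}, or factor of i.i.d.

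\paragraph{Main result}
There are absolute constants $L$ and $k_0$ such that the next three theorems hold for all $k\ge k_0$ and $1\le y\le k$. Recall $I$ and $\eps_k$ from \eqref{eq:I}.

\begin{theorem}\label{thm:mp}
Let $R=R(n)$ and $Q=Q(n)$ satisfy $R\ln Q=o(\ln n)$. For all large $n$ and every $(R,Q)$-algorithm,
\[
\p(\text{some possible output is a near-solution})\le e^{-n(I-L\eps_k)}.
\]
\end{theorem}

By averaging, the seeds and rules may have any joint distribution independent of $\Phi$. The condition $o(\ln n)$ cannot be replaced by $O(\ln n)$, because with distinct seeds every assignment is a possible output.

\begin{theorem}\label{thm:local}
For every sequential local algorithm and all large $n$, the output is a near-solution with probability at most $e^{-n(I-L\eps_k)}$.
\end{theorem}

It follows by a union bound that $o(e^{n(I-L\eps_k)})$ runs of such an algorithm fail to find a solution w.h.p. This remains true if each run ends with an exhaustive search of the Hamming ball of radius $n\ln y/(2k)$ around its output.

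\begin{theorem}\label{thm:alg}
There is a local algorithm of radius one that outputs a satisfying assignment with probability at least $e^{-n(I+L\eps_k)}$ for all large $n$. Moreover, w.h.p.\ either $\Phi$ is unsatisfiable or the same lower bound holds conditionally on $\Phi$.
\end{theorem}

\section{Proof of the main result}\label{sec:main}

From now on $k$ is large, and $n$ is large in terms of $k$ and the sequences $R,Q$. An event is \emph{overwhelming} if it fails with probability $O(e^{-3n})$. We write $h$ for the binary entropy in nats, and set
\begin{equation}\label{eq:par}
g=\frac{\ln(y\ln k)}{k}\le\frac{2\ln k}{k},\qquad \lambda=\ln^2k,\qquad m=\lceil\ln k\rceil,\qquad A=\Bigl\{0,\frac1m,\dots,1\Bigr\}.
\end{equation}
Except in Sections \ref{sec:red} and \ref{sec:alg}, we fix an $(R,Q)$-algorithm with $R\ln Q=o(\ln n)$. All estimates are uniform in its seeds and rules.

\subsection{Stages and continuity of the spread}

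Let $T=(R+1)n$. For a \emph{stage} $t=rn+j\in\{0,\dots,T\}$ with $0\le j<n$, put $\rho_t(v)=r+1$ if $v\le j$, and $\rho_t(v)=r$ otherwise. The view of $v$ at stage $t$ is $\chi_t(v)=c_{\rho_t(v)}(v)$. Variables with equal views form a \emph{class}. For $z\in[0,1]^n$, let $z^t_v$ be the average of $z$ over the class of $v$ at stage $t$. The classes at stage $0$ do not depend on $\Phi$, and $x\in\{0,1\}^n$ is a possible output exactly when $x^T=x$.

\begin{lemma}\label{lem:cont}
For all $z\in[0,1]^n$ and $t<T$, we have $|D(z^{t+1})-D(z^t)|\le2/n$. Also, changing one coordinate of $z$ changes $D(z)$ and each $D(z^t)$ by at most $2/n$.
\end{lemma}

\begin{proof}
A class $C$ contributes $2ab/(a+b)$ to $nD(z^t)$, where $a=\sum_{v\in C}z_v$ and $b=|C|-a$. Both partial derivatives of this function lie in $[0,2]$. Passing from $t$ to $t+1$ removes one variable from a class and adds it to another, possibly empty, class. The removal lowers the sum by an amount in $[0,2]$, and the addition raises it by an amount in $[0,2]$. The second claim follows from the same bound on the derivatives.
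\end{proof}

The \emph{type} of a slot $u$ at stage $t$ is the pair $(\chi_t(\nu(u)),e_{\rho-1}(u))$, where $\rho=\rho_t(\nu(u))$ and the second entry is omitted if $\rho=0$. Choose $\eta=\eta(k)>0$ with $(m+1)\eta\ln(1+k2^k/\eta)\le1/k$. Let $\GG_t$ be the event that there are at most $\eta n$ classes and at most $\eta n$ types at stage $t$. Write $N_\tau$ for the number of slots of type $\tau$. There are at most $k2^kn$ slots, so the inequality of arithmetic and geometric means gives, on $\GG_t$,
\begin{equation}\label{eq:few}
\prod_{\text{classes }C}(|C|+1)\le e^{n/k},\qquad \prod_{\text{types }\tau}(N_\tau+1)^{m+1}\le e^{n/k}.
\end{equation}

\begin{lemma}\label{lem:sparse}
(a) For every $\eps>0$ there is $\eps'>0$ such that, with overwhelming probability, every set of at most $\eps'n$ variables occupies at most $\eps n$ slots.

(b) The event $\bigcap_{t\le T}\GG_t$ is overwhelming, and $\GG_0$ always holds.
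\end{lemma}

\begin{proof}
The probability that (a) fails is at most $2^n2^{kM}(\eps')^{\eps n}$, which is at most $e^{-3n}$ for small $\eps'$.

For (b), apply (a) with $\eps=\eta/2$ and put $\Delta=k2^k/\eps'$. At most $\eps'n$ variables have degree above $\Delta$. They occupy at most $\eta n/2$ slots, so at each stage they account for at most $\eta n/2$ classes and $\eta n/2$ types. The number of possible histories is at most $(R+1)k2^kQ^{1+kR}=n^{o(1)}$. Hence the variables of degree at most $\Delta$ account for only $n^{o(1)}$ classes and types. At stage $0$ there are at most $Q$ of each.
\end{proof}

\subsection{Rewiring the formula}

Let $\FF_t$ be the $\sigma$-field generated by the signs, the views $(\chi_t(v))_{v\in[n]}$ and the types of all slots at stage $t$. It determines the classes, the event $\GG_t$, and the class to which each $\nu(u)$ belongs.

Let $\pi=(\pi_v)_{v\in[n]}$ be a family of probability measures on $A$. Given $\Phi$, attach independent random variables $Z_u\sim\pi_{\nu(u)}$ to the slots, and write $\e'$ for the expectation over them. For $\beta>0$ define
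\begin{equation}\label{eq:Psi}
\Psi_\beta(\pi)=\sum_{a=1}^M\e'\bigl(1-e^{-\beta X_a}\bigr),\qquad X_a=\prod_{i=1}^kZ_{(a,i)}^{[s(a,i)]}.
\end{equation}
For $z\in A^n$, let $\pi^t(z)$ be the family in which $\pi_v$ is the empirical distribution of $z$ on the class of $v$ at stage $t$. Then $\Psi_\beta(\pi^t(z))$ is $\FF_t$-measurable. For $\sigma\in\{0,1\}^n$ each $X_a$ is $0$ or $1$, so
\begin{equation}\label{eq:PsiH}
\Psi_\beta(\pi^t(\sigma))=(1-e^{-\beta})H(\sigma^t).
\end{equation}

\begin{lemma}\label{lem:rewire}
For every stage $t$, every $z\in A^n$ and every $\beta>0$, on the event $\GG_t$ we have
\[
\e\bigl[e^{-\beta H(z)}\,\big|\,\FF_t\bigr]\le\exp\bigl\{n/k-\Psi_\beta(\pi^t(z))\bigr\}.
\]
\end{lemma}

\begin{proof}
Fix $\Phi$, and let classes and types refer to $\Phi$ at stage $t$. Let $\Phi'$ have the same signs and another map $\nu'$. We claim that $\Phi'$ lies in the same atom of $\FF_t$ as $\Phi$ if and only if
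\begin{enumerate}
\item[(i)] $\nu'(u)$ and $\nu(u)$ lie in the same class for every slot $u$, and
\item[(ii)] every variable $w$ with $\rho_t(w)\ge1$ occupies the same number of slots of each type under $\nu'$ as under $\nu$.
\end{enumerate}
Condition (i) is necessary because the type of $u$ records the class of its variable. Condition (ii) is necessary because the view of $w$ records the types of its slots.

Conversely, assume (i) and (ii), and mark the views and histories in $\Phi'$ by primes. We have $c'_0=c_0$ and $e'_0=e_0$. Suppose that $e'_{r-1}=e_{r-1}$ on all slots. If $\rho_t(w)\ge r$, then the type of a slot of $w$ determines its history $e_{r-1}$, so (ii) gives $c'_r(w)=c_r(w)$. If $r\le\min(\lfloor t/n\rfloor,R)$, this applies to every $w$, and (i) gives $c_r(\nu'(u))=c_r(\nu(u))$ for every $u$. The messages of round $r$ are then the same in both formulas, so $e'_r=e_r$. By induction, all views and types at stage $t$ agree. This proves the claim.

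Given $\FF_t$, the map $\nu$ is uniform subject to (i) and (ii), and these conditions constrain the different types separately. The restrictions of $\nu$ to different types are therefore conditionally independent. Consider a type $\tau$, let $C$ be the class of its variables, and let $\pi_C$ be the empirical distribution of $z$ on $C$. There are two cases.

If $\rho_t=0$ on $C$, the slots of type $\tau$ receive independent uniform elements of $C$. The values $z_{\nu(u)}$ on these slots are then i.i.d.\ with law $\pi_C$.

Otherwise $\nu$ is uniform among the maps from these slots to $C$ that take each value equally often. The values $z_{\nu(u)}$ are then distributed as $N_\tau$ i.i.d.\ samples from $\pi_C$, conditioned to have empirical distribution $\pi_C$. By the method of types \cite[Theorem 11.1.4]{CT}, the conditioning event has probability at least $(N_\tau+1)^{-(m+1)}$.

By \eqref{eq:few}, the conditional law of $(z_{\nu(u)})_u$ is thus at most $e^{n/k}$ times the law of the independent variables $(Z_u)_u$ associated with $\pi^t(z)$. Hence
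\[
\e\bigl[e^{-\beta H(z)}\,\big|\,\FF_t\bigr]\le e^{n/k}\prod_{a=1}^M\e'e^{-\beta X_a},
\]
and the inequality $x\le e^{-(1-x)}$ finishes the proof.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:mp}}

Define the lowest energy that the algorithm can reach at spread $g$ by
\begin{equation}\label{eq:Hstar}
H_*=\min\bigl\{H(p):\ p\in[0,1]^n,\ \ p=p^t\text{ for some }t\le T,\ \ g-2/n\le D(p)\le g\bigr\}.
\end{equation}
The following estimate is proved in Section \ref{sec:gap}.

\begin{theorem}\label{thm:gap}
There is an overwhelming event $\EE$ such that
\[
\e\bigl[\one_\EE\,e^{-\lambda H_*}\bigr]\le\exp\{-\lambda n(y-19\ln k)/k\}.
\]
\end{theorem}

Apply Jensen's inequality to the concave function $x\mapsto x^{(1-1/k)/\lambda}$ and add $\p(\EE^c)$. Since $y\le k$, we obtain
\begin{equation}\label{eq:jensen}
\e\,e^{-(1-1/k)H_*}\le\exp\{-n(y-20\ln k)/k\}.
\end{equation}

Suppose that a possible output $x$ is within distance $n\ln y/(2k)\le gn/2$ of an assignment $\sigma$ with $H(\sigma)\le n/k$. Since $x$ is Boolean and constant on the final classes,
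\[
D(\sigma^T)\le\frac2n\sum_v|\sigma^T_v-x_v|=\frac2n\sum_v|\sigma_v-x_v|\le g .
\]
Let $t$ be the first stage with $D(\sigma^t)\le g$. By Lemma \ref{lem:cont}, $\sigma$ belongs to $\SSS_t$, where
\[
\SSS_0=\{\sigma:D(\sigma^0)\le g\},\qquad \SSS_t=\{\sigma:g-2/n\le D(\sigma^t)\le g\}\quad(t\ge1).
\]
The set $\SSS_t\subseteq\{0,1\}^n$ is $\FF_t$-measurable, and $\SSS_0$ is deterministic.

We next bound the size of $\SSS_t$. For $p\in(0,1)$ and $w=p(1-p)$,
\[
h(p)-w\ln\frac1w=p^2\ln\frac1p+(1-p)^2\ln\frac1{1-p}\le2w .
\]
The function $w\ln(e^2/w)$ is concave and increasing on $[0,1]$. So every vector $p$ with $D(p)\le g$ satisfies $\sum_vh(p_v)\le n\theta$, where
\begin{equation}\label{eq:theta}
\theta=\frac g2\ln\frac{2e^2}{g}\le\frac g2\ln(15k)=\frac{\ln k\,\ln y}{2k}+O(\eps_k).
\end{equation}
The number of $\sigma$ with $\sigma^t=p$ is a product of binomial coefficients, and is at most $\exp\sum_vh(p_v)$. On $\GG_t$ there are at most $e^{n/k}$ possible vectors $\sigma^t$, by \eqref{eq:few}. Therefore $|\SSS_t|\le e^{n\theta+n/k}$ on $\GG_t$.

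Take $\beta=\ln k$ and use $\one\{H(\sigma)\le n/k\}\le e^{\beta n/k}e^{-\beta H(\sigma)}$. By Lemma \ref{lem:sparse}(b), the probability in Theorem \ref{thm:mp} is at most
\begin{equation}\label{eq:union}
O(e^{-3n})+e^{\beta n/k}\sum_{t=0}^T\e\Bigl[\one_{\GG_t}\sum_{\sigma\in\SSS_t}e^{-\beta H(\sigma)}\Bigr].
\end{equation}
For $\sigma\in\SSS_0$, independence of the clauses gives $\e e^{-\beta H(\sigma)}\le\exp\{-(1-1/k)M2^{-k}\}$, which is smaller than the right side of \eqref{eq:jensen}. For $t\ge1$ and $\sigma\in\SSS_t$, we have $H(\sigma^t)\ge H_*$. So Lemma \ref{lem:rewire} and \eqref{eq:PsiH} give, on $\GG_t$,
\[
\sum_{\sigma\in\SSS_t}\e\bigl[e^{-\beta H(\sigma)}\,\big|\,\FF_t\bigr]\le e^{n\theta+2n/k}\,e^{-(1-1/k)H_*}.
\]
Taking expectations and using \eqref{eq:jensen}, we find that \eqref{eq:union} is at most
\[
O(e^{-3n})+(T+1)\exp\Bigl\{n\Bigl(\theta-\frac yk+\frac{21\ln k+2}{k}\Bigr)\Bigr\}.
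\]
Since $T=e^{o(n)}$ and $I\le1$, the theorem follows from \eqref{eq:theta}. \qed

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:red}

We simulate the algorithm by message passing, and guess its output at the few variables where the simulation could fail. Let $f$ be the rule and $\ell$ the radius. Choose $\eps\in(0,\frac12)$ with $h(\eps)+\eps\le1/k$.

Call $v$ \emph{tame} if all variables of $B_\ell(v)$ have degree at most $\Delta$. At most $kM/\Delta$ variables have larger degree. By $\ell$ applications of Lemma \ref{lem:sparse}(a), we can choose a constant $\Delta$ such that, with overwhelming probability, at most $\eps n/2$ variables are not tame.

Truncate both coordinates of every label to $q$ binary digits. Let $f_q$ be the more likely value of $f$ given the ball, the partial assignment and the truncated labels, with ties resolved as $0$. Call a tame variable \emph{regular} if the truncated priorities in its ball are distinct, and $f=f_q$ on its labelled ball for every partial assignment. Up to isomorphism there are finitely many tame balls and partial assignments. By martingale convergence, for any $\zeta>0$ we can therefore choose $q$ so that, given $\Phi$, each tame variable is regular with probability at least $1-\zeta$.

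The ball of a tame variable meets the balls of at most $b=b(k,\Delta,\ell)$ tame variables. If more than $\eps n/2$ tame variables are not regular, then at least $\eps n/(2b)$ of them have pairwise disjoint balls. This has probability at most $2^n\zeta^{\eps n/(2b)}\le e^{-3n}$ for small $\zeta$. So, with overwhelming probability, all but $\eps n$ variables are regular.

A \emph{hint} is a set $S$ of at most $\eps n$ variables together with Boolean values on $S$. There are at most $e^{n/k}$ hints. Given the truncated labels and a hint, we define a message passing algorithm whose seeds contain these data. It has $2^q$ phases, one for each truncated priority, in increasing order. In each phase the variables spend $\ell$ rounds forwarding the clauses, seeds and previously set values that they have learned in that phase. They use the truncated priorities as names, and send a blank in place of any message too long to describe part of a tame ball. The variables with the current truncated priority are then set. They use the hint if they lie in $S$, and $f_q$ otherwise, with default value $0$ if they cannot reconstruct a tame ball.

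This is an $(R,Q)$-algorithm with $R$ and $Q$ independent of $n$, and the resulting assignment is a possible output. Every regular variable reconstructs its ball correctly. Suppose that the hint consists of the variables that are not regular, with the values given to them by the original algorithm. Then induction over the phases shows that the two algorithms have the same output. The truncated labels are independent of $\Phi$, so we may condition on them, apply Theorem \ref{thm:mp} to each hint, and sum. The factor $e^{n/k}$ and the term $O(e^{-3n})$ are absorbed by increasing $L$. \qed

\section{The gap at intermediate overlap}\label{sec:gap}

We now prove Theorem \ref{thm:gap}. Put $G=6\ln k/k$. For a fixed $z\in[0,1]^n$, let $X(z)$ denote the contribution of one random clause to $H(z)$. Averaging over the $k$ independent literals gives
\begin{equation}\label{eq:moments}
\e X(z)=2^{-k},\qquad \e X(z)^2=2^{-k}(1-D(z))^k .
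\end{equation}
Let $\ZZ=\{z\in A^n:D(z)\ge g-3/k\}$. For $z\in\ZZ$ we have $(1-D(z))^k\le e^3/(y\ln k)$. Using $1-e^{-x}\ge x-x^2/2$, $\lambda=\ln^2k$ and $e^3/2<11$, we get
\begin{equation}\label{eq:mean}
M\,\e\bigl(1-e^{-\lambda X(z)}\bigr)\ge\lambda n\gamma\quad\text{for all }z\in\ZZ,\qquad\text{where }\gamma=\frac{y-11\ln k}{k}.
\end{equation}

\subsection{A uniform bound at large spread}

\begin{lemma}\label{lem:uniform}
With overwhelming probability, every stage $t$ and every $z\in\ZZ$ with $D(z^t)\ge G-2/n$ satisfy
\begin{equation}\label{eq:uniform}
\Psi_\lambda(\pi^t(z))\ge\lambda n(\gamma-2/k).
\end{equation}
\end{lemma}

\begin{proof}
For a deterministic family $\pi$, write $\overline\Psi(\pi)=\e\Psi_\lambda(\pi)$, and let $p(\pi)\in[0,1]^n$ be its vector of means. Suppose that $D(p(\pi))\ge5\ln k/k$. Then $\Psi_\lambda(\pi)/\lambda$ is a sum of $M$ independent nonnegative terms. The $a$-th term is at most $\e'X_a$, which is distributed as $X(p(\pi))$. By \eqref{eq:moments} and $M\le2^kn$, the second moments of the terms sum to at most $nk^{-5}$.

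A sum of independent nonnegative variables $Y_a$ falls more than $x$ below its mean with probability at most $\exp\{-x^2/(2\sum_a\e Y_a^2)\}$. This is Chernoff's bound combined with $e^{-u}\le1-u+u^2/2$ for $u\ge0$. Hence
\begin{equation}\label{eq:tail}
\p\bigl(\Psi_\lambda(\pi)<\overline\Psi(\pi)-\lambda n/k\bigr)\le e^{-k^3n/2}.
\end{equation}

There are at most $(8^k+1)^{(m+1)n}\le e^{k^2n}$ families whose weights are all multiples of $8^{-k}$. With overwhelming probability, the event in \eqref{eq:tail} occurs for none of those with $D(p(\pi))\ge5\ln k/k$. An arbitrary family can be rounded to one with such weights by moving each $\pi_v$ at most $4^{-k}$ in total variation. This changes $D(p(\pi))$ by at most $2\cdot4^{-k}$, and changes $\Psi_\lambda(\pi)$ and $\overline\Psi(\pi)$ by at most $Mk4^{-k}\le k2^{-k}n$. So, with overwhelming probability,
\[
\Psi_\lambda(\pi)\ge\overline\Psi(\pi)-2\lambda n/k\qquad\text{for all }\pi\text{ with }D(p(\pi))\ge G-2/n .
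\]

Now take $\pi=\pi^t(z)$, so that $p(\pi)=z^t$. The function $\overline\Psi$ depends on $\pi$ only through the mixture $\frac1n\sum_v\pi_v$, which here is the empirical distribution of $z$. Thus $\overline\Psi(\pi)$ equals the left side of \eqref{eq:mean}, and \eqref{eq:uniform} follows.
\end{proof}

\subsection{Rounding and counting}

The next lemma replaces a fractional vector by one on the grid $A$, as in Maurey's empirical method \cite{Pis}. The grid is fine enough to preserve almost all of the spread.

\begin{lemma}\label{lem:round}
With overwhelming probability, there are $z\in\ZZ$ and a stage $t$ such that $D(z^t)\le G$ and $H(z)\le H_*+2n/k$.
\end{lemma}

\begin{proof}
The probability that more than $n/k$ clauses contain a repeated variable is at most $2^M(k^2/n)^{n/k}\le e^{-3n}$. Fix a formula for which this does not happen, and let $p=p^t$ attain the minimum in \eqref{eq:Hstar}.

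Choose the coordinates $z_v$ independently, with $mz_v\sim\mathrm{Bin}(m,p_v)$, and write $\e_z$ for the expectation over them. Then
\[
\e_zH(z)\le H_*+\frac nk,\qquad \e_zD(z)=\Bigl(1-\frac1m\Bigr)D(p)\ge g-\frac2k-\frac2n,\qquad \e_zD(z^t)\le D(p)\le\frac G3 .
\]
The first bound holds because a clause without repetitions contributes a multilinear term to $H$. The second uses $g/m\le2/k$, and the third uses the concavity of $D$.

By Lemma \ref{lem:cont} and the bounded differences inequality, the event that $z\in\ZZ$ and $D(z^t)\le G$ has probability $1-o(1)$, uniformly in the formula. Since $0\le H\le M$, the conditional mean of $H(z)$ on this event is at most $H_*+n/k+o(n)$. Some outcome therefore has all the required properties.
\end{proof}

\begin{lemma}\label{lem:count}
On $\GG_t$, the number of $z\in A^n$ with $D(z^t)\le G$ is at most $\exp\{7\lambda n\ln k/k\}$.
\end{lemma}

\begin{proof}
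Let $x_v=\one\{z^t_v>1/2\}$. This vector is constant on classes, so by \eqref{eq:few} it has at most $e^{n/k}$ possible values. Since $\min(p,1-p)\le2p(1-p)$,
\[
\sum_v|z_v-x_v|=\sum_v\min(z^t_v,1-z^t_v)\le nD(z^t)\le Gn .
\]
Given $x$, the vector $z$ is determined by the nonnegative integers $m|z_v-x_v|$, whose sum is at most $J=\lfloor mGn\rfloor$. There are $\binom{n+J}{J}\le(e(1+n/J))^J\le k^J$ choices for them. Finally, $n/k+mGn\ln k\le7n\ln^3k/k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}

Let $\EE$ be the intersection of $\bigcap_t\GG_t$ with the events of Lemmas \ref{lem:uniform} and \ref{lem:round}. Define
\[
\ZZ_0=\{z\in\ZZ:D(z^0)\le G\},\qquad \ZZ_t=\{z\in\ZZ:D(z^t)\le G\text{ and \eqref{eq:uniform} holds}\}\quad(t\ge1).
\]
The set $\ZZ_t$ is $\FF_t$-measurable, and $\ZZ_0$ is deterministic.

On $\EE$, take $z$ from Lemma \ref{lem:round}, and let $t$ be the \emph{first} stage with $D(z^t)\le G$. If $t\ge1$, then $D(z^t)\ge G-2/n$ by Lemma \ref{lem:cont}, so \eqref{eq:uniform} holds by Lemma \ref{lem:uniform}. Thus $z\in\ZZ_t$ whether or not $t=0$. It follows that
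\[
\one_\EE\,e^{-\lambda H_*}\le e^{2\lambda n/k}\sum_{t=0}^T\one_{\GG_t}\sum_{z\in\ZZ_t}e^{-\lambda H(z)} .
\]
For $z\in\ZZ_0$, independence of the clauses and \eqref{eq:mean} give $\e e^{-\lambda H(z)}\le e^{-\lambda n\gamma}$. For $t\ge1$ and $z\in\ZZ_t$, Lemma \ref{lem:rewire} gives, on $\GG_t$,
\[
\e\bigl[e^{-\lambda H(z)}\,\big|\,\FF_t\bigr]\le e^{n/k-\lambda n(\gamma-2/k)} .
\]
Combining these bounds with Lemma \ref{lem:count}, we conclude that
\[
\e\bigl[\one_\EE\,e^{-\lambda H_*}\bigr]\le(T+1)\exp\Bigl\{-\lambda n\Bigl(\gamma-\frac{7\ln k+5}{k}\Bigr)\Bigr\}\le\exp\Bigl\{-\lambda n\,\frac{y-19\ln k}{k}\Bigr\}.
\]
This proves the theorem. \qed

\section{A matching algorithm}\label{sec:alg}

In this section we prove Theorem \ref{thm:alg}. We analyse the algorithm with a solution planted, and return to the original model through a lower bound on the number of solutions, following the planting method of \cite{ACO}.

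\subsection{The number of solutions}

Let $Z$ be the number of satisfying assignments of $\Phi$. Then
\begin{equation}\label{eq:EZ}
2^{-n}\e Z=(1-2^{-k})^M\ge\exp\{-n(y/k+2^{-k})\}.
\end{equation}
We use the known fact that, for large $k$, a random formula with $M_1=\lfloor(2^k\ln2-k)n\rfloor$ clauses is satisfiable w.h.p.\ \cite{AP,DSS}.

\begin{lemma}\label{lem:Z}
W.h.p., either $Z=0$ or $Z\ge\frac14e^{-k2^{-k}n}\,\e Z$.
\end{lemma}

\begin{proof}
Let $Z_0=\frac12(1-2^{-k})^{M-M_1}$. Since $2^n(1-2^{-k})^{M_1}\le2e^{k2^{-k}n}$, it suffices to show that $\p(0<Z<Z_0)\to0$. If $M>M_1$, then $Z_0<1$ and there is nothing to prove. Otherwise, add $M_1-M$ independent clauses to $\Phi$. When $Z<Z_0$, the expected number of surviving solutions is less than $\frac12$. So $\p(Z<Z_0)$ is at most twice the probability that the enlarged formula is unsatisfiable.
\end{proof}

If $y\le\ln^2k$, then $I\ge y/k-\eps_k$. In that case \eqref{eq:EZ} and Lemma \ref{lem:Z} show that a uniformly random assignment already satisfies Theorem \ref{thm:alg}. We assume from now on that $y>\ln^2k$.

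\subsection{One round of bit flipping}

Set
\[
\delta=\frac1{2k}\ln\frac{y}{60\ln k},\qquad b=(1-\delta)^{k-1},\qquad y'=\frac{y}{1-2^{-k}} .
\]
Then $0<\delta\le\ln k/(2k)$, so $b=(1+o_k(1))e^{-k\delta}$ and $y'b^2\ge59\ln k$. The algorithm has three steps.
\begin{enumerate}
\item Choose $x\in\{0,1\}^n$ uniformly at random.
\item Simultaneously flip every variable that lies in more than $y'(1-b/2)$ clauses violated by $x$. Call the result $x'$.
\item Flip each variable of $x'$ independently with probability $k^{-2}$, and output the result.
\end{enumerate}
This is a local algorithm of radius one. The second step is Gallager's bit flipping rule \cite{Gal}. As in \cite{LY}, we rely on the starting point to fall within distance of order $n\ln k/k$ of a solution. Let $j=\lfloor\delta n\rfloor$, and write $d$ for the Hamming distance.

\begin{lemma}\label{lem:flip}
Fix $\sigma$ and $x$ with $d(\sigma,x)=j$. Then
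\[
\p\bigl(d(x',\sigma)>n/k^2\ \big|\ H(\sigma)=0\bigr)\le e^{-n/(20k^6)}.
\]
\end{lemma}

\begin{proof}
Under the conditioning, the clauses are independent and uniform among those satisfied by $\sigma$. Let $W$ be the set where $x$ and $\sigma$ differ. A clause violated by $x$ is satisfied by $\sigma$ exactly when it contains a variable of $W$. So the number of clauses that contain $v$ and are violated by $x$ is binomial. Its mean is $y'+o(1)$ if $v\in W$, and $y'(1-b)+o(1)$ if $v\notin W$. The threshold in Step 2 lies halfway between these values, and Chernoff's bound gives
\[
\p\bigl(x'_v\ne\sigma_v\,\big|\,H(\sigma)=0\bigr)\le\exp\{-y'b^2/12+o(1)\}\le k^{-4}.
\]
Hence $d(x',\sigma)$ has conditional mean at most $n/k^4$.

This distance depends only on the clauses violated by $x$, and inserting one such clause changes it by at most $k$. Each clause is violated by $x$ with probability at most $1/(2^k-1)$. The martingale obtained by revealing the clauses one at a time thus has increments bounded by $2k$, and conditional variances summing to at most $Mk^2/(2^k-1)\le2k^2n$. By Freedman's inequality \cite{Fre}, an upward deviation of $u=n/(2k^2)$ has probability at most
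\[
\exp\Bigl\{-\frac{u^2}{2(2k^2n+2ku/3)}\Bigr\}\le e^{-n/(20k^6)}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}

There are $Z\binom nj$ pairs $(\sigma,x)$ with $H(\sigma)=0$ and $d(\sigma,x)=j$. Call such a pair good if $d(x',\sigma)\le n/k^2$, and bad otherwise. For a good pair, the algorithm starts at $x$ and outputs $\sigma$ with probability at least
\[
2^{-n}\,k^{-2n/k^2}(1-k^{-2})^n\ge2^{-n}e^{-n/k}.
\]
These events are disjoint for distinct pairs.

By Lemma \ref{lem:flip}, the expected number of bad pairs is at most $e^{-n/(20k^6)}\binom nj\e Z$. In particular, the expected number of good pairs is at least $\frac12\binom nj\e Z$. Since $k2^{-k}<1/(20k^6)$, Markov's inequality and Lemma \ref{lem:Z} also show that, w.h.p., either $Z=0$ or at least half of the pairs are good. The unconditional success probability, and w.h.p.\ the conditional one whenever $Z>0$, are therefore at least
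\[
\frac18\binom nj\,2^{-n}\e Z\,\exp\{-n/k-k2^{-k}n\}.
\]
Finally,
\[
\lim_{n\to\infty}\frac1n\ln\binom nj=h(\delta)\ge\delta(\ln k-\ln\ln k)=\frac{\ln k\,\ln y}{2k}-O(\eps_k).
\]
Together with \eqref{eq:EZ}, this gives the bound $e^{-n(I+L\eps_k)}$. \qed

\end{document}
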